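\documentclass[12pt]{article}
\usepackage{theorem}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
{\theorembodyfont{\rm}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
}

\newcommand{\ra}{\rightarrow}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\oM}{\overline{M}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\tg}{\widetilde{\gamma}}
\newcommand{\pf}{\noindent{\em proof:} }

\title{Level structures and rational curves on the moduli space
of curves in positive characteristic}
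\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper concerns rational curves on moduli spaces in
characteristic $p$.  The underlying question goes back to Severi:
can the general curve of genus $g$ be made to vary with a free
parameter?  We show that it cannot, in every characteristic and for
all large $g$, if it carries a full level structure of any level
$N\ge 2$ prime to $p$.

Over the complex numbers, $M_g$ is of general type for $g\ge 24$
\cite{HM}, \cite{EH}, so neither $M_g$ nor any of its finite covers
is uniruled.  This reasoning is not valid in characteristic $p$.
An inseparable map kills pluricanonical forms, and there are
unirational varieties of general type \cite{Sh}.

The obstructions that remain are $p$-adic.  Ekedahl \cite{Ek} showed
that a group of order $p$ cannot act freely on a smooth projective
unirational variety (see also \cite{Cr}).  Esnault \cite{Es} showed
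that the number of points of such a variety over $\bF_q$ is $1$
modulo $q$.  Obstructions of this kind were applied by Riedl and Woolf
\cite{RW} to complete intersections.  Sawin \cite{Sa} used one to
prove that $\oM_{1,n}$ is not uniruled for $n\ge p\ge 11$.
His argument depends on knowing the Frobenius eigenvalues in terms of
elliptic modular forms, and no such description is available in large
genus.

The space $M_g[N]$ of curves with level $N$ structure offers
something else, namely an action of $\Sp_{2g}(\bZ/N)$.  If an element
of order $p$ has no fixed point on a compactification, Ekedahl's idea
applies.  But wild automorphisms of stable curves do produce fixed
points, and for given $N$ and large $g$ one cannot count on avoiding
them.  Our approach is to allow fixed points and to twist the
Frobenius instead.  We choose an element $\sigma$ of $p$-power order
so that each of its fixed points determines an abelian variety with
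complex multiplication by a $p$-power cyclotomic field.  Since $p$ is
totally ramified in this field, the Frobenius of that abelian variety
is determined up to a root of unity.  We can therefore find a twisted
form of the moduli space on which $\sigma$ fixes no {\em rational}
point.  The number of rational points is then divisible by $p$.

The outcome is Theorem~\ref{thm:main}:
{\em in characteristic $p$, the space $M_g[N]$ is not uniruled for any
$N\ge 2$ prime to $p$ and any $g\ge \max(21,(p-1)/2)$.}
More precisely, for a prime $\ell\neq p$ and $g\ge 2$, the space
$M_g[\ell]$ fails to be uniruled whenever $p$ divides the order of
$\Sp_{2g}(\bF_\ell)$, outside an explicit finite list of triples
$(p,\ell,g)$.  For example, this covers $M_g[3]$ in characteristic
two for $g\ge 4$, and $M_g[2]$ in characteristic three for $g\ge 9$.
The same statements hold for abelian varieties
(Theorem~\ref{thm:Ag}).  Non-unirationality holds for the level cover
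of any family with full monodromy (Theorem~\ref{thm:unirational}).

The argument needs the group.  It does not decide whether $M_g$ itself
is uniruled in characteristic $p$, and it says nothing when $p$ is
prime to the order of $\Sp_{2g}(\bZ/N)$.

\

We work over $k=\overline{\bF}_p$.  Varieties are irreducible.
A variety $X$ is {\em unirational} if it is dominated by a projective
space, and {\em uniruled} if it is dominated by $\bP^1\times Z$ with
$\dim Z=\dim X-1$; the maps may be inseparable.  Neither property is
affected by enlarging the algebraically closed ground field, so the
results on moduli spaces hold over any such field of
characteristic $p$.

Throughout, $g\ge 2$ and $\ell\neq p$ is a prime.  We fix a compatible
system of roots of unity in $k$.  For $N$ prime to $p$, the coarse
moduli spaces of smooth curves and of principally polarized abelian
varieties with symplectic level $N$ structure are denoted $M_g[N]$ and
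$A_g[N]$.  They are irreducible (\cite{DM} \S 5, \cite{FC} IV.6).
We write $V=\bF_\ell^{2g}$, with its standard symplectic form, and
$G=\Sp(V)$.  Group actions are not assumed to be faithful.

\section{Finite geometry}
\subsection{Elementary facts about symplectic groups}
\label{subsect:symp}

The order of $G$ is $\ell^{g^2}\prod_{i=1}^g(\ell^{2i}-1)$.
It is divisible by $p$ whenever $2g\ge p-1$.
Unless $(g,\ell)=(2,2)$, every proper normal subgroup of $G$ lies in
$\{\pm 1\}$.

Let $\zeta$ be a complex root of unity of order $p^a>2$, and put
$$2h=[\bQ(\zeta):\bQ]=p^{a-1}(p-1), \qquad R=\bZ[\zeta]/\ell.$$
The form
$$\langle x,y\rangle=
\mathrm{Tr}_{\bQ(\zeta)/\bQ}\left((\zeta-\zeta^{-1})x\bar{y}\right)$$
on $\bZ[\zeta]$ is alternating.  It is nondegenerate modulo $\ell$,
because $\ell$ is unramified and $\zeta-\zeta^{-1}$ is a unit away
from $p$.  Thus $R$ is a symplectic space of dimension $2h$, and its
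form is preserved by the group
$$U=\{u\in R: u\bar{u}=1\}.$$
If $h\le g$ we choose an orthogonal decomposition
\begin{equation}\label{eq:decomp}
V=V_0\oplus V_1, \qquad V_1\simeq R.
\end{equation}
Letting $U$ act trivially on $V_0$, we regard it as an abelian
subgroup of $G$.

\subsection{Units of norm one}

The roots of unity in $\bQ(\zeta)$ are the $\pm\zeta^i$.  They form a
cyclic group of order $w$, where $w=2p^a$ for odd $p$ and $w=2^a$ for
$p=2$.  Let $U_0\subset U$ be the image of this group.

\begin{lem}\label{lem:units}
If $\ell^h-1>w$ then $U\neq U_0$.
\end{lem}
\pf
The group $U$ is a product of cyclic groups, indexed by the primes
$\mathfrak{l}$ of $\bQ(\zeta+\zeta^{-1})$ over $\ell$.  The factor at
$\mathfrak{l}$ has order $\mathrm{N}\mathfrak{l}-1$ or
$\mathrm{N}\mathfrak{l}+1$, as $\mathfrak{l}$ is split or inert in
$\bQ(\zeta)$.  The image of $\zeta$ has order $p^a$ in each factor.
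If there are several factors then $U$ is not cyclic, whereas $U_0$ is.
If there is only one then $|U|\ge \ell^h-1>|U_0|$.  $\square$

\begin{defn}\label{defn:adm}
The triple $(p,\ell,g)$ is {\em admissible} in either of the following
cases.  In each case we fix commuting elements $\sigma,\gamma\in G$.
\begin{enumerate}
\item{$2g<p-1$ and $p$ divides $|G|$.  We take $\sigma$ of order $p$
and $\gamma=1$.}
\item{For some $p^a>2$ we have $h\le g$ and $U\neq U_0$.  We take
$\sigma=\zeta\in U$ and $\gamma\in U-U_0$.}
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:list}
Suppose that $p$ divides $|G|$.  Then $(p,\ell,g)$ is admissible,
except possibly in the following cases:
$$
\begin{array}{c|cccccc}
p    & 2 & 3 & 3 & 5 & 5 & 7\\
\hline
\ell & 3 & 2 & 5,\,7 & 2 & 3 & 2\\
\hline
g    & \le 3 & \le 8 & 2 & \le 9 & \le 9 & \le 20
\end{array}
$$
In particular, every triple with $g\ge \max(21,(p-1)/2)$ is
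admissible.
\end{prop}
\pf
We may assume $2g\ge p-1$, and we apply Lemma~\ref{lem:units}.
For $p\ge 11$ take $a=1$; here $2^{(p-1)/2}-1>2p$.
For the smaller primes, the inequality $\ell^h-1>w$ holds with
these choices:
$$
\begin{array}{c|ccc|ccc|cc|cc}
p    & 2&2&2 & 3&3&3 & 5&5 & 7&7\\
\hline
\ell & 3&5&\ge 7 & 2&5,\,7&\ge 11 & 2,\,3&\ge 7 & 2&\ge 3\\
\hline
p^a  & 16&8&4 & 27&9&3 & 25&5 & 49&7\\
\hline
h    & 4&2&1 & 9&3&1 & 10&2 & 21&3
\end{array}
$$
Outside the listed exceptions we have $h\le g$.  $\square$

We note for later use that no triple with $(g,\ell)=(2,2)$ is
admissible.  Indeed, $p^a$ would have to be $3$ or $5$, and in both
cases $|U|=p^a$.

\section{Arithmetic geometry}
\subsection{A compactification of $A_g[\ell]$}
\label{subsect:compact}

To have a universal family even when $\ell=2$, we pass to level
$\ell^2$.  Put $\tG=\Sp_{2g}(\bZ/\ell^2)$.  The reduction map
$\tG\ra G$ is surjective, and its kernel $H$ is an $\ell$-group.
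By \cite{FC} IV.6.7 and V.5.8, there is a smooth projective toroidal
compactification $\tT$ of $A_g[\ell^2]$, over which the universal
abelian scheme extends to a semi-abelian scheme $\cA$.  The group
$\tG$ acts compatibly on $\tT$ and $\cA$.  The quotient
$$T=\tT/H$$
is a projective compactification of $A_g[\ell]$ with an action of $G$.

We shall use finite fields $\bF_q\subset k$ such that
\begin{equation}\label{eq:q}
q=r^2, \qquad r \text{ a power of } p, \qquad
r\equiv 1 \pmod{\ell^2}.
\end{equation}
Every finite subfield of $k$ lies in one of these.  All the objects
above, including the group actions and the universal level structure,
are defined over $\bF_q$.  We write $F$ for the $q$-power Frobenius
endomorphism of any $k$-scheme defined over $\bF_q$.

The group scheme $\cA[\ell]$ is \'etale and separated over $\tT$, and
the level structure identifies it with $V$ over the interior.  By
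Zariski's main theorem this extends to an open imbedding
$$\cA[\ell]\hookrightarrow V\times \tT.$$
It is equivariant for $\tG$, which acts on $V$ through $G$, and for
$F$, which acts trivially on $V$.  The fiber of $\cA$ at
$y\in \tT(k)$ is an extension
$$0\ra S\ra \cA_y\ra B\ra 0$$
of an abelian variety by a torus.  Set $W=S[\ell]\subset V$.
Grothendieck's orthogonality theorem (\cite{Gr} \S\S 2--3) gives
\begin{equation}\label{eq:orth}
\cA_y[\ell]=W^{\perp}, \qquad B[\ell]=W^{\perp}/W.
\end{equation}

\subsection{Analysis of the fixed points}

\begin{prop}\label{prop:fixed}
Let $(p,\ell,g)$ be admissible and let $q$ satisfy (\ref{eq:q}).
Then no point of $T(k)$ is fixed by both $\sigma$ and $\gamma F$.
\end{prop}
\pf
Suppose that $x$ is such a point.  Choose $y\in\tT(k)$ over $x$, with
stabilizer $I\subset\tG$.  The group $I$ maps onto the stabilizer of
$x$ in $G$, and the kernel $I\cap H$ is an $\ell$-group.  Hence
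$\sigma$ has a lift $s\in I$ of the same order.  There is also a lift
$\tg\in \tG$ of $\gamma$ with $\tg F(y)=y$.

We first arrange that $\tg$ commutes with $s$.  Since $F$ commutes
with $\tG$ and is bijective on points, $F(y)$ also has stabilizer $I$.
It follows that $\tg$ normalizes $I$.  As $\gamma$ commutes with
$\sigma$, the element $\tg s\tg^{-1}$ is another lift of $\sigma$ to
$I$.  These two lifts generate Sylow $p$-subgroups of
$(I\cap H)\rtimes\langle s\rangle$, so they are conjugate under
$I\cap H$.  Multiplying $\tg$ on the left by a suitable element of
$I\cap H$, we get $\tg s=s\tg$.

We now have commuting endomorphisms $s$ and $\phi=\tg F$ of $\cA_y$.
They preserve $S$ and descend to $B$.  On $\cA_y[\ell]\subset V$ they
act as $\sigma$ and $\gamma$.

Let $P_S$ be the characteristic polynomial of $s$ on the cocharacter
lattice of $S$, and $P_B$ its characteristic polynomial on the Tate
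module $T_\ell B$.  Both have integer coefficients, so they are
products of cyclotomic polynomials $\Phi_{p^j}$, $j\ge 0$.  By
(\ref{eq:orth}) and the duality between $W$ and $V/W^{\perp}$,
\begin{equation}\label{eq:charpoly}
\det(t-\sigma\mid V)\equiv P_S(t)^2P_B(t) \pmod{\ell}.
\end{equation}
In the first case of Definition~\ref{defn:adm} the degree is less than
$p-1$, so only $\Phi_1=t-1$ can occur.  Since $\sigma$ is semisimple,
this forces $\sigma=1$, a contradiction.

In the second case the left side of (\ref{eq:charpoly}) is
$(t-1)^{2g-2h}\Phi_{p^a}(t)$.  The $\Phi_{p^j}$ are pairwise coprime
modulo $\ell$.  Therefore $P_S$ is a power of $t-1$, and $P_B$ is
$\Phi_{p^a}$ times a power of $t-1$.  In the notation of
(\ref{eq:decomp}), we get $W\subset V_0$ and $V_1\subset W^{\perp}$,
and $V_1$ maps isomorphically onto $(s-1)B[\ell]$.

Consider the abelian subvariety $B_1=(s-1)B$.  It has dimension $h$,
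and $\bZ[\zeta]$ acts on it with $\zeta$ acting as $s$.  The order of
$s$ is prime to $\ell$, so $(s-1)T_\ell B$ is a direct summand of
$T_\ell B$ and equals $T_\ell B_1$.  We obtain an isomorphism of
$R$-modules
\begin{equation}\label{eq:B1}
B_1[\ell]\simeq V_1\simeq R,
\end{equation}
under which $\phi$ becomes multiplication by $\gamma$.

The module $T_\ell B_1\otimes\bQ_\ell$ is free of rank one over
$\bQ(\zeta)\otimes\bQ_\ell$, so $\bQ(\zeta)$ is its own commutant in
$\End(B_1)\otimes\bQ$.  Thus $\phi$ acts on $B_1$ as an element
$\pi\in\bZ[\zeta]$.  Let $e$ be the order of $\tg$.  Then $y$ is
rational over $\bF_{q^e}$, and $\phi^e=F^e$ is the Frobenius of $B$
over this field.  By Weil's theorem, all conjugates of $\pi$ have
absolute value $r$.  In particular,
$$\pi\bar{\pi}=r^2.$$
There is only one prime of $\bZ[\zeta]$ over $p$, so $\pi$, $\bar\pi$,
and $r$ generate the same ideal.  Hence $\pi/r$ is an algebraic
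integer whose conjugates all have absolute value one.  By Kronecker's
theorem it is a root of unity.  Since $r\equiv 1\pmod{\ell}$,
(\ref{eq:B1}) shows that $\gamma\in U_0$, contrary to its choice.
$\square$

\subsection{Counting points on chain connected varieties}

A variety of dimension $d$ is {\em rationally smooth} if its
$\ell$-adic dualizing complex is $\bQ_\ell(d)[2d]$.  Its cohomology
then satisfies Poincar\'e duality.  The quotient of a smooth
projective variety by a finite group is rationally smooth, even if the
order of the group is divisible by $p$.  A projective variety is
{\em rationally chain connected} if, over every algebraically closed
extension of $k$, any two points are joined by a chain of rational
curves.

We need Esnault's theorem \cite{Es} with smoothness weakened to
rational smoothness.  The argument is essentially hers.

\begin{prop}\label{prop:Esnault}
Let $X$ be a projective variety defined over $\bF_q$, rationally
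smooth and rationally chain connected.  For $i>0$, each eigenvalue of
$F$ on $H^i(X,\bQ_\ell)$ is $q$ times an algebraic integer.
\end{prop}
\pf
The assertion may be checked after a finite extension of $\bF_q$.
Let $d=\dim X$ and $x_0\in X(k)$.  Over the algebraic closure of
$k(X)$, the generic point of $X$ is rationally equivalent to $x_0$.
Spreading this out as in \cite{BS}, we find a rational equivalence
$$m\Delta_X\sim m(X\times x_0)+Z, \qquad m>0,$$
where $Z$ is supported on $D\times X$ for some closed $D\subsetneq X$.
We may assume that $D$ is defined over $\bF_q$.  Let a $d$-cycle $C$
on $X\times X$ act by
$$H^i(X)\ra H_{2d-i}(X), \qquad
\alpha\mapsto \mathrm{pr}_{1*}(\mathrm{pr}_2^*\alpha\cap [C]).$$
The diagonal gives the Poincar\'e duality isomorphism.  The cycle
$X\times x_0$ gives zero when $i>0$, and the map given by $Z$ factors
through $H_{2d-i}(D)$.  Dualizing, we see that $H^j(X)\ra H^j(D)$ is
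injective for $j<2d$.

The eigenvalues on $H^i(X)$, $i>0$, are therefore of the form
$q^d/\beta$, with $\beta$ an eigenvalue on $H^j(D)$ and $j=2d-i$.
By \cite{De2} \S 3.3, $\beta$ is an algebraic integer with
$\beta\bar\beta=q^n$ for some integer $n\le j$, and it is divisible by
$q^{j-d+1}$ if $j>d-1$.  Hence $q^{d-1}/\beta=q^{d-1-n}\bar\beta$ is
an algebraic integer.  $\square$

\begin{prop}\label{prop:count}
Let $(p,\ell,g)$ be admissible.  Let $X$ be a rationally smooth
projective variety with an action of $G$ and an equivariant morphism
$X\ra T$.  Then $X$ is not rationally chain connected.
\end{prop}
\pf
Choose $q$ as in (\ref{eq:q}) so that $X$, the action, and the
morphism are defined over $\bF_q$.  Let $\Sigma\subset X(k)$ be the
set of fixed points of $\gamma F$.  It is finite, because $\gamma F$
is the Frobenius of a twisted form of $X$.  The $p$-group
$\langle\sigma\rangle$ commutes with $\gamma F$, so it acts on
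$\Sigma$.  By Proposition~\ref{prop:fixed} it fixes no element, and
$$|\Sigma|\equiv 0 \pmod{p}.$$

The eigenvalues of $\gamma F$ on cohomology are those of $F$
multiplied by roots of unity.  If $X$ were rationally chain connected,
the Lefschetz formula for the twisted form and
Proposition~\ref{prop:Esnault} would give $|\Sigma|\equiv 1\pmod{q}$.
$\square$

\begin{rem}[Bibliographic note]
In the first case of Definition~\ref{defn:adm}, this is a form of
Ekedahl's obstruction \cite{Ek}.  The practice of counting fixed
points of Frobenius composed with an automorphism is familiar from
\cite{DL}.  What allows us to reach every level is the second case,
where $\sigma$ does have fixed points on $T$.
\end{rem}

\section{Birational geometry}
\subsection{Generalities on equivariant models}

We do not have resolution of singularities, but the following
substitute suffices.

\begin{lem}\label{lem:model}
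Let $X_0$ be a variety with an action of $G$ and an equivariant
rational map to $A_g[\ell]$.  There is a normal, rationally smooth,
projective $G$-variety $X$ with an equivariant morphism $X\ra T$, such
that $k(X)$ is a finite purely inseparable extension of $k(X_0)$,
compatibly with $G$.  If $X_0$ is unirational or uniruled then so
is $X$.
\end{lem}
\pf
Replace $X_0$ by an equivariant projective model, and then by the
closure of the graph of its map to $T$.  Let $\bar{G}$ be the image of
$G$ in $\Aut(X_0)$.  By \cite{dJ} Theorem 7.3, there are a smooth
projective variety $Y$, a finite group $\Gamma\subset\Aut(Y)$ with a
surjection $\Gamma\ra\bar{G}$, and an equivariant alteration
$Y\ra X_0$, such that $k(Y)^{\Gamma}$ is purely inseparable over
$k(X_0)^{\bar G}$.  Put
$$X=Y/\ker(\Gamma\ra\bar{G}).$$
Comparing degrees shows that $k(X)$ is the compositum of $k(X_0)$ and
$k(Y)^{\Gamma}$, so it is purely inseparable over $k(X_0)$.
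In particular a Frobenius twist of $X_0$ dominates $X$, which gives
the last assertion.  $\square$

A unirational projective variety is rationally chain connected, since
a limit of rational curves is a connected union of rational curves.
Combining Lemma~\ref{lem:model} and Proposition~\ref{prop:count}, we
obtain

\begin{thm}\label{thm:unirational}
If $(p,\ell,g)$ is admissible, no variety with an action of $G$ and an
equivariant rational map to $A_g[\ell]$ is unirational.
\end{thm}

This applies to the level $\ell$ cover of the base of any family of
principally polarized abelian varieties with monodromy group $G$
modulo $\ell$.  The hyperelliptic Jacobians are one example, for odd
$p$ and $\ell$ \cite{AP}.

\subsection{Inertia and fibrations}

To pass from unirational to uniruled, we show that $G$ must preserve
the general fiber of any equivariant fibration.  Statements of this
kind for congruence covers are due to Farb, Kisin, and Wolfson
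\cite{FKW}.  The use of local monodromy to prove them is taken from
Brosnan and Fakhruddin \cite{BF}.

\begin{defn}
A $G$-variety $X$ of dimension $d$ has {\em maximal inertia} if some
subgroup $J\simeq(\bZ/\ell)^d$ of $G$ preserves a valuation of
$k(X)/k$ with residue field $k$.
\end{defn}

Valuations extend uniquely to purely inseparable extensions, so this
property passes from $X_0$ to the model $X$ of Lemma~\ref{lem:model}.

\begin{lem}\label{lem:valuation}
Suppose that $J\simeq(\bZ/\ell)^d$ acts faithfully on a field
extension $E/k$, preserving a valuation $v$ of $E/k$ with residue
field $k$.  Then $E$ has transcendence degree at least $d$.
\end{lem}
\pf
Taking the residue of $j(f)/f$ defines a homomorphism
$$J\ra \Hom(v(E^{\times}),k^{\times}).$$
Its kernel is the wild inertia group, which is a $p$-group
(\cite{ZS} VI \S 12) and so is trivial.  Hence there are $d$ elements
of $E$ whose values are independent in
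$v(E^{\times})\otimes\bF_\ell$.  These values are independent over
$\bZ$, so the elements are algebraically independent.  $\square$

\begin{prop}\label{prop:uniruled}
Let $(p,\ell,g)$ be admissible.  Let $X_0$ be a $G$-variety with
maximal inertia and an equivariant rational map to $A_g[\ell]$.
Then $X_0$ is not uniruled.
\end{prop}
\pf
Suppose it is, and let $X$ be as in Lemma~\ref{lem:model}.  Then $X$
is covered by a proper family of connected one-cycles with rational
components.  Adding translates, we make the family $G$-stable.  Call
two points equivalent if they are joined by a chain of its members.

We use the quotient theorem of Campana and Koll\'ar-Miyaoka-Mori, in
the form \cite{Ko} IV.4.16, which holds for normal proper varieties in
any characteristic.  It provides a dense open $X^{\circ}\subset X$ and
a proper surjective morphism
$$\psi:X^{\circ}\ra Z$$
whose fibers are equivalence classes.  Moreover, any two points of a
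fiber are joined by a chain of bounded length.  The fibers are
therefore rationally chain connected, and $e=\dim X-\dim Z$ is
positive.

Shrink $Z$ so that it is smooth.  Since $X^{\circ}$ is rationally
smooth, we have $\psi^!\bQ_\ell=\bQ_\ell(e)[2e]$.  By Deligne's
generic base change theorem (\cite{De1} 1.9), the formation of this
complex commutes with restriction to fibers over a dense open subset
of $Z$.  Thus a general fiber, with its reduced structure, has
dualizing complex $\bQ_\ell(e)[2e]$.  It is connected, so by duality
it is irreducible, and it is rationally smooth.

Let $E$ be the algebraic closure of $k(Z)$ in $k(X)$.  It consists of
the functions that are constant on general fibers.  Since $G$ permutes
the equivalence classes, it acts on $E$.  The kernel of this action is
normal in $G$, and $(g,\ell)\neq(2,2)$, so there are two possibilities.
\begin{enumerate}
\item{The kernel is $G$.  Then $G$ preserves a general fiber, and this
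fiber maps equivariantly to $T$.  This contradicts
Proposition~\ref{prop:count}.}
\item{The kernel lies in $\{\pm 1\}$, which has order prime to $\ell$.
Then the group $J$ given by maximal inertia acts faithfully on $E$.
Restricting the valuation to $E$ and applying
Lemma~\ref{lem:valuation}, we get $\dim Z\ge\dim X$.  This contradicts
$e>0$.  $\square$}
\end{enumerate}

\subsection{Example of $A_g[N]$}
\label{subsect:Ag}

Maximal inertia comes from totally degenerate families.  Consider a
semi-abelian scheme over $k[[t_1,\ldots,t_d]]$ that is a principally
polarized abelian scheme away from $t_1\cdots t_d=0$.  Assume that its
closed fiber is a torus, with character group $M$.  Its periods have
the form
$$\tau(m,m')=(\text{unit})\cdot\prod_i t_i^{b_i(m,m')},
\qquad m,m'\in M,$$
where the $b_i$ are integral symmetric bilinear forms, the
{\em monodromy pairings}.  The $\ell$-torsion of the generic fiber is
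an extension of $M/\ell M$ by $\Hom(M,\mu_\ell)$, whose class is the
Kummer class of the periods (\cite{FC} Chapter III).

Units in this ring are $\ell$-th powers.  If we restrict to the field
$$\Lambda=k((t_1))\cdots((t_d)),$$
the family therefore acquires a level $\ell$ structure over
$\Lambda'=\Lambda(t_1^{1/\ell},\ldots,t_d^{1/\ell})$.  The element
$(c_1,\ldots,c_d)$ of
$$J=\mathrm{Gal}(\Lambda'/\Lambda)\simeq(\bZ/\ell)^d$$
changes this structure by the unipotent transformation attached to
$\sum c_ib_i$.  So $J$ imbeds in $G$ if the $b_i$ are linearly
independent modulo $\ell$.  The usual rank $d$ valuation of $\Lambda'$
is preserved by $J$ and has residue field $k$.  This proves

\begin{lem}\label{lem:cusp}
Let $X_0$ be a $G$-variety of dimension $d$.  Suppose there is a
family as above, with the $b_i$ independent modulo $\ell$, and a
dominant $J$-equivariant morphism $\Spec\Lambda'\ra X_0$.  Then $X_0$
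has maximal inertia.
\end{lem}

\begin{thm}\label{thm:Ag}
Let $N$ be prime to $p$, with a prime factor $\ell$ such that
$(p,\ell,g)$ is admissible.  Then $A_g[N]$ is not uniruled.
\end{thm}
\pf
The map $A_g[N]\ra A_g[\ell]$ is finite and surjective, so we may take
$N=\ell$.  Complete a smooth toroidal compactification of the moduli
stack of principally polarized abelian varieties at a zero-dimensional
stratum (\cite{FC} IV.5.7).  This gives a family as above with
$d=g(g+1)/2$.  The $b_i$ generate a smooth cone of top dimension, so
they are a basis for the lattice of integral symmetric forms.  The
classifying map $\Spec\Lambda'\ra A_g[\ell]$ is dominant and
$J$-equivariant.  Now apply Lemma~\ref{lem:cusp} and
Proposition~\ref{prop:uniruled}.  $\square$

\subsection{Application to $M_g[N]$}

Some exceptions in small genus are unavoidable.  In odd
characteristic, $M_2[2]$ is birational to the moduli space of six
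ordered points on the line, and $M_3[2]$ to that of seven ordered
points in the plane.  Both are rational, although $3$ and $5$ divide
$|\Sp_4(\bF_2)|$, and $3$, $5$, and $7$ divide $|\Sp_6(\bF_2)|$.
We do not claim that every entry in the table of
Proposition~\ref{prop:list} is a true exception.

\begin{thm}\label{thm:main}
Let $g\ge 2$ and let $N\ge 2$ be prime to $p$.
\begin{enumerate}
\item{Suppose that $N$ has a prime factor $\ell$ such that $p$ divides
$|\Sp_{2g}(\bF_\ell)|$ and $(p,\ell,g)$ is not among the exceptions of
Proposition~\ref{prop:list}.  Then $M_g[N]$ is not uniruled in
characteristic $p$.}
\item{If $g\ge\max(21,(p-1)/2)$, then $M_g[N]$ is not uniruled in
characteristic $p$, for every such $N$.}
\end{enumerate}
\end{thm}
\pf
In either case, Proposition~\ref{prop:list} gives a prime factor
$\ell$ of $N$ with $(p,\ell,g)$ admissible.  As before, we may take
$N=\ell$.  The Torelli map $M_g[\ell]\ra A_g[\ell]$ is
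$G$-equivariant.  By Proposition~\ref{prop:uniruled}, it is enough to
show that $M_g[\ell]$ has maximal inertia.

Choose a $3$-edge-connected trivalent graph $\Pi$ with $d=3g-3$ edges.
We may take the theta graph for $g=2$, the complete graph on four
vertices for $g=3$, and the prism over a $(g-1)$-gon for $g\ge 4$.
Let $C$ be the stable curve with rational components and dual graph
$\Pi$.  Its universal deformation has base $k[[t_1,\ldots,t_d]]$,
where $t_i$ smooths the $i$-th node.  The relative Jacobian is a
family of the kind considered in \S\ref{subsect:Ag}, with
$M=H_1(\Pi,\bZ)$.  Orient the edges, and let $m_i$ be the coefficient
of the $i$-th edge in a cycle $m$.  The Picard-Lefschetz formula
(\cite{Gr} \S 12) reads
$$b_i(m,m')=m_im'_i.$$

Fix $j$.  After the $j$-th edge is deleted, Menger's theorem gives two
edge-disjoint paths between its endpoints.  Closing them up, we get
cycles $m$ and $m'$ whose only common edge is the $j$-th.  Then
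$$\sum_i c_ib_i(m,m')=\pm c_j,$$
so the $b_i$ are linearly independent modulo $\ell$.  The classifying
map $\Spec\Lambda'\ra M_g[\ell]$ is $J$-equivariant, and it is
dominant because the deformation is universal.  Lemma~\ref{lem:cusp}
shows that $M_g[\ell]$ has maximal inertia.  $\square$

\begin{thebibliography}{FKW}

\bibitem[AP]{AP}
J. Achter and R. Pries,
The integral monodromy of hyperelliptic and trielliptic curves,
{\em Math. Ann.} {\bf 338} (2007), 187--206.

\bibitem[BS]{BS}
S. Bloch and V. Srinivas,
Remarks on correspondences and algebraic cycles,
{\em Amer. J. Math.} {\bf 105} (1983), 1235--1253.

\bibitem[BF]{BF}
P. Brosnan and N. Fakhruddin,
Fixed points, local monodromy, and incompressibility of congruence
covers, {\em J. Algebraic Geom.} {\bf 33} (2024).

\bibitem[Cr]{Cr}
R. Crew,
Etale $p$-covers in characteristic $p$,
{\em Compositio Math.} {\bf 52} (1984), 31--45.

\bibitem[dJ]{dJ}
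A. J. de Jong,
Smoothness, semi-stability and alterations,
{\em Publ. Math. IH\'ES} {\bf 83} (1996), 51--93.

\bibitem[De1]{De1}
P. Deligne,
Th\'eor\`emes de finitude en cohomologie $\ell$-adique, in
{\em Cohomologie \'etale (SGA $4\frac12$)},
Lecture Notes in Math. 569, Springer-Verlag, 1977.

\bibitem[De2]{De2}
P. Deligne,
La conjecture de Weil II,
{\em Publ. Math. IH\'ES} {\bf 52} (1980), 137--252.

\bibitem[DL]{DL}
P. Deligne and G. Lusztig,
Representations of reductive groups over finite fields,
{\em Ann. of Math. (2)} {\bf 103} (1976), 103--161.

\bibitem[DM]{DM}
P. Deligne and D. Mumford,
The irreducibility of the space of curves of given genus,
{\em Publ. Math. IH\'ES} {\bf 36} (1969), 75--109.

\bibitem[EH]{EH}
D. Eisenbud and J. Harris,
The Kodaira dimension of the moduli space of curves of genus $\ge 23$,
{\em Invent. Math.} {\bf 90} (1987), 359--387.

\bibitem[Ek]{Ek}
T. Ekedahl,
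Sur le groupe fondamental d'une vari\'et\'e unirationnelle,
{\em C. R. Acad. Sci. Paris S\'er. I Math.} {\bf 297} (1983), 627--629.

\bibitem[Es]{Es}
H. Esnault,
Varieties over a finite field with trivial Chow group of $0$-cycles
have a rational point,
{\em Invent. Math.} {\bf 151} (2003), 187--191.

\bibitem[FC]{FC}
G. Faltings and C.-L. Chai,
{\em Degeneration of abelian varieties},
Springer-Verlag, Berlin, 1990.

\bibitem[FKW]{FKW}
B. Farb, M. Kisin, and J. Wolfson,
The essential dimension of congruence covers,
{\em Compos. Math.} {\bf 157} (2021), 2407--2432.

\bibitem[Gr]{Gr}
A. Grothendieck,
Mod\`eles de N\'eron et monodromie, Expos\'e IX in {\em SGA 7 I},
Lecture Notes in Math. 288, Springer-Verlag, 1972.

\bibitem[HM]{HM}
J. Harris and D. Mumford,
On the Kodaira dimension of the moduli space of curves,
{\em Invent. Math.} {\bf 67} (1982), 23--86.

\bibitem[Ko]{Ko}
J. Koll\'ar,
{\em Rational curves on algebraic varieties},
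Springer-Verlag, Berlin, 1996.

\bibitem[RW]{RW}
E. Riedl and M. Woolf,
Rational curves on complete intersections in positive characteristic,
arXiv:1609.05958.

\bibitem[Sa]{Sa}
W. Sawin,
$\overline{M}_{1,n}$ is usually not uniruled in characteristic $p$,
arXiv:1702.04404.

\bibitem[Sh]{Sh}
T. Shioda,
An example of unirational surfaces in characteristic $p$,
{\em Math. Ann.} {\bf 211} (1974), 233--236.

\bibitem[ZS]{ZS}
O. Zariski and P. Samuel,
{\em Commutative algebra}, vol. II,
Van Nostrand, Princeton, 1960.

\end{thebibliography}
\end{document}
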